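\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Ou}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\sC}{\mathsf C}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\bT}{\mathbf T}
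\newcommand{\kk}{\mathbf k}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\one}{\mathbf 1}

\title{The Gromov--Witten/Pairs Correspondence for Terminal 3-Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We formulate and prove a Gromov--Witten/stable pairs correspondence for every projective 3-orbifold with terminal singularities, with primary insertions and all descendants supported at points. No toric, Calabi--Yau or positivity hypothesis is needed. At a point of index $r$ the classes of stable pairs are labelled by $r$-cores, and a core corresponds to its Schur function in the twisted Gromov--Witten descendants. Twisted Chern characters correspond to the vertex operators of the basic representation of $\widehat{\mathfrak{sl}}_r$.
\end{abstract}

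\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Curves on a smooth projective 3-fold can be counted as maps or as sheaves. The conjecture of Maulik--Nekrasov--Okounkov--Pandharipande \cite{MNOP}, restated for stable pairs in \cite{PT}, says that the two generating series agree after a change of variable. It is known for toric 3-folds \cite{MOOP,MPT,PP1}, for toric pairs \cite{MR}, and for many complete intersections \cite{PP2}. Pardon \cite{Pa} proved it, with primary insertions, whenever $-K$ is nef.

With an orbifold version in view, Zhou \cite{Zh} constructed Donaldson--Thomas theory and its degeneration formula for all smooth projective Deligne--Mumford 3-folds. Lin \cite{Lin} did the same for stable pairs, and the Gromov--Witten counterparts are in \cite{AGV,AF}. The orbifold correspondences we know in the literature, such as \cite{Ro,ZZ}, concern Gorenstein orbifolds whose twisted sectors have age one. There the extra K-theory variables are exponentials of the twisted Gromov--Witten variables. An orbifold version of Pardon's method, by Bryan and Thimm, is mentioned in \cite{KT}.

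The orbifolds of the minimal model program are of a different kind. A terminal quotient singularity of a 3-fold is not Gorenstein and has no crepant resolution, and its twisted sectors have fractional ages. The virtual dimension is quadratic in the K-class of a sheaf, but linear in the numbers of twisted markings of a map. So one cannot expect a change of variables to relate the two theories.

In this paper we find the correspondence for these orbifolds and prove it for all of them, for instance for the 95 families of Fano weighted hypersurfaces. At a point of index $r$, each theory has a space of insertions which is a model of the basic representation of $\widehat{\mathfrak{sl}}_r$. Stable pairs give the homogeneous model of Frenkel--Kac \cite{FK}, and stable maps give the principal model of Lepowsky--Wilson \cite{LW}. The correspondence is the isomorphism between the two. Vertex operators play a different role for smooth 3-folds in \cite{OOP}.

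\subsection{Outline}

We work over $\C$. A \emph{terminal 3-orbifold} is a smooth 3-dimensional Deligne--Mumford stack $\cX$ with projective coarse space $X$ and finitely many orbifold points, each of the form
$$[\C^3/\mu_r]\ \text{ with weights }(b,-b,1),\qquad 0<b<r,\quad \gcd(b,r)=1.$$
These are the canonical stacks of projective 3-folds with terminal quotient singularities \cite{Re}. The integers $r,b$ depend on the orbifold point $x$. Put
$$\epsilon_k=(-1)^{\lfloor kb/r\rfloor}\quad(k\in\Z),\qquad \theta=(-1)^b.$$
We write $h(\square)$ for the hook length of a box of a partition and $c(\square)$ for its content (column minus row). An \emph{$r$-core} is a partition with no hook length divisible by $r$.

\smallskip
\emph{Stable pairs.} Let $\varrho$ be the standard character of $\mu_r$. A stable pair $[\Ou_\cX\to F]$ has rank one and trivial determinant. So the derived fibre of $F$ at $x$ lies in the square of the augmentation ideal of $\Z[\varrho]/(\varrho^r-1)$. This square is generated by $(1-\varrho^b)(1-\varrho^{-b})$, whose annihilator is spanned by the regular representation. Counting boxes by content modulo $r$ is a bijection from $r$-cores to $\Z^r/\Z(1,\dots,1)$. Hence there is a unique $r$-core $\lambda$ with
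$$[F|_x]=(1-\varrho^b)(1-\varrho^{-b})\sum_{\square\in\lambda}\varrho^{-bc(\square)}.$$
The insertion $[\lambda]$ restricts an integral to the pairs with this core.

Decompose the fibre at $x$ of the universal complex as $\bigoplus_{j\in\Z/r}\mathbb I_j\otimes\varrho^{-bj}$. The descendants of the twisted sectors are, up to constants and indexing, the classes
$$\ch^\omega_k=\sum_j\omega^j\ch_k(\mathbb I_j),\qquad \omega\in\mu_r\setminus\{1\},\quad k\ge1.$$
Let $\cA_x$ be the free module over $\C[\ch_k^\omega]$ with basis the symbols $[\lambda]$. For $\gamma\in H^*(X)$, the insertion $\tau_n(\gamma)$ is the slant product of $\gamma$ with $\ch_{n+2}$ of the universal sheaf. Let $\mathsf n(F)=\int_\cX\ch_3(F)\in\Q$, using the ordinary Chern character. For a numerical curve class $\beta$ and an insertion $B$, set
\begin{equation}\label{ZPT}
Z_\PT(\cX;B)_\beta=\int_{[P(\cX,\beta)]^{\mathrm{vir}}}(-1)^{\chi(F)}q^{\mathsf n(F)}\,B .
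\end{equation}

\smallskip
\emph{Stable maps.} We use possibly disconnected twisted stable maps \cite{AGV} with no contracted connected component. Marked gerbes are not trivialized, and $\psi$-classes come from the coarse curve. Set
\begin{equation}\label{ZGW}
Z_\GW(\cX;B)_\beta=\sum_g(-1)^{g-1}\hbar^{\,2g-2+c_1(\cX)\cdot\beta}\,\langle B\rangle_{g,\beta}.
\end{equation}
Let $\one_{k/r}$ be the twisted sector of $e^{2\pi ik/r}$ at $x$. Let $\Lambda'_x=\C[p_k: r\nmid k]$, where the $p_k$ are the power sum symmetric functions. We read elements of $\Lambda'_x$ as insertions by the rule
\begin{equation}\label{pk}
p_k=\epsilon_{-k}\;r\,c_k\;\hbar^{1-k/r}\;\tau_{\lfloor k/r\rfloor}(\one_{k/r}),
\qquad c_k=\prod_{j=0}^{\lfloor k/r\rfloor}\Big(\frac kr-j\Big).
\end{equation}
The Schur function $s_\lambda$ of an $r$-core lies in $\Lambda'_x$. Define the sign
$$\sigma(\lambda)=\prod_{\square\in\lambda}\big(-\epsilon_{h(\square)}\,\epsilon_{-c(\square)}\big).$$

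We write $Z_\PT\doteq Z_\GW$ if $Z_\PT$ is the expansion of a rational function of a root of $q$, and this function becomes $Z_\GW$ under $q^\alpha=e^{-\alpha\hbar}$. The variables of \cite{MNOP} are our $-q$ and $i\hbar$. In the theorems below, $\cX$ is any terminal 3-orbifold, $\gamma_i\in H^{\ge2}(X,\Q)$, and $x$ runs over the orbifold points.

\begin{thm}[Correspondence -- primary version]\label{thm1}
For any cores $\lambda_x$,
$$Z_\PT\Big(\cX;\prod_i\tau_0(\gamma_i)\prod_x[\lambda_x]\Big)_\beta\doteq
Z_\GW\Big(\cX;\prod_i\tau_0(\gamma_i)\prod_x\sigma(\lambda_x)\,s_{\lambda_x}\Big)_\beta .$$
\end{thm}

To include descendants, consider the vertex operators on $\Lambda'_x$,
$$\Gamma_\omega(w)=\exp\Big(\sum_{n>0}\frac{\omega^n-1}{n}\,p_nw^n\Big)\exp\Big(\sum_{n>0}(1-\omega^{-n})\,w^{-n}\frac{\partial}{\partial p_n}\Big).$$
Define $\Phi:\cA_x\to\Lambda'_x$ by
$$\Phi\Big(\prod_j\ch^{\omega_j}_{k_j}\cdot[\lambda]\Big)=\prod_j\Big(\frac{(-\theta)^{k_j}}{k_j!}\,[w^{rk_j}]\,\Gamma_{\omega_j}(w)\Big)\;\sigma(\lambda)s_\lambda .$$
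Let $\varpi_n$ denote $\tau_n(\pt)$ for stable pairs and $(-\hbar)^{-n}\tau_n(\pt)$ for stable maps. Our main result contains Theorem \ref{thm1}.

\begin{thm}[Correspondence -- descendant version]\label{thm2}
The map $\Phi$ is an isomorphism. For any $A_x\in\cA_x$ and $B=\prod_i\tau_0(\gamma_i)\prod_j\varpi_{n_j}$,
$$Z_\PT\Big(\cX;B\prod_xA_x\Big)_\beta\doteq Z_\GW\Big(\cX;B\prod_x\Phi(A_x)\Big)_\beta .$$
\end{thm}

Thus the two theories, with all their twisted insertions, determine each other. The main step is a formula that removes one orbifold point.

\begin{thm}[Resolution formula]\label{thm3}
Given $r,b$ and $A\in\cA_x$, there are a toric resolution $W$ of $\C^3/\mu_r$ and finitely many triples $(c_i,m_i,M_i)$ with the following property. Here $c_i\in\C(q^{1/2r})$, $m_i$ is a vector of intersection numbers with the exceptional divisors, and $M_i$ is a monomial in the $\varpi_n$.

Let $\cX$ have a point $x$ of this type, let $\beta$ be a curve class, and let $B$ be a product of the other insertions above. Let $\cY$ be obtained by inserting $W$ at $x$, in suitable coordinates. Then
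\begin{align*}
Z_\PT(\cX;B\,A)_\beta&=\sum_ic_i(q)\,Z_\PT(\cY;B\,M_i)_{(\beta,m_i)},\\
Z_\GW(\cX;B\,\Phi(A))_\beta&=\sum_ic_i(e^{-\hbar})\,Z_\GW(\cY;B\,M_i)_{(\beta,m_i)}.
\end{align*}
If $A=[\lambda]$, one can take all $M_i=1$.
\end{thm}

\begin{eg}
Let $\cX=\Pj(1,1,1,2)$. Let $\beta$ be the class of a line through the vertex and $\gamma$ the class of a line in the plane at infinity. Write $\one=\one_{1/2}$. Then
$$\Phi([(2,1)])=\tfrac13\hbar^{3/2}\tau_0(\one)^3+\tfrac12\hbar^{-1/2}\tau_1(\one).$$
Direct calculation gives $Z_\PT(\cX;\tau_0(\gamma)[(2,1)])_\beta=-1$, and
$$\langle\tau_1(\one)\tau_0(\gamma)\rangle_0=2,\qquad\langle\tau_1(\one)\tau_0(\gamma)\rangle_1=-\tfrac16,\qquad\langle\tau_0(\one)^3\tau_0(\gamma)\rangle_0=-\tfrac14 .$$
So $Z_\GW=-1+(\frac1{12}-\frac1{12})\hbar^2+O(\hbar^4)$, as the theorem requires.
\end{eg}

The proof degenerates $\cX$ along a weighted blow-up of $x$ in which one weight is very large. Curves of bounded degree can then reach $x$ only along one axis, and the local problem becomes a one-leg calculation with free fermions. The idea of exchanging descendants and relative conditions by degeneration comes from \cite{MP}. Very unequal weights are an algebraic form of the thin ellipsoids used in \cite{MSi}.

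Section 2 sets up the local models. Section 3 computes the orbifold in both theories, and Section 4 expresses the answer through a resolution. Section 5 proves Theorem \ref{thm3}. The resolutions usually contain $K$-positive curves, even when $\cX$ is Fano, so Section 6 shows how to apply Pardon's theorem in their presence. Section 7 proves Theorem \ref{thm2}.

We do not compare stable pairs with ideal sheaves, and we do not treat descendants of untwisted classes other than the point. Theorem \ref{thm3} is proved algebraically, whereas Theorems \ref{thm1} and \ref{thm2} use Pardon's theorem for complex analytic families.

\section{Local models}

In Sections 2--5 we fix a point $x$ and write $\cA,\Lambda'$ for $\cA_x,\Lambda'_x$. We also allow $x$ to be an ordinary point. Then $r=1$, $b=0$ and $\cA=\Lambda'=\C$.

\subsection{Fock space}

We use the infinite wedge as in \cite{OP}. Take a vector space with basis $\mathbf e_h$, $h\in\Z+\frac12$, and operators $\sH\mathbf e_h=h\mathbf e_h$ and $\sS\mathbf e_h=\mathbf e_{h+1}$. Identify its charge zero wedge space with $\Lambda=\C[p_1,p_2,\dots]$ by $s_\nu=\bigwedge_i\mathbf e_{\nu_i-i+1/2}$. We call $|\nu|$ the \emph{energy} of $s_\nu$.

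An operator $A=\sum_{n\le n_0}a_n(\sH)\sS^n$ has a normally ordered action $\widehat A$ on $\Lambda$. The difference $[\widehat A,\widehat B]-\widehat{[A,B]}$ is a scalar, to which only terms with opposite powers of $\sS$ contribute. We have $\widehat{\sS^n}=p_n$ for $n>0$. The operator $\sF=\frac12\widehat{\sH^2}$ acts on $s_\nu$ by $c(\nu)=\sum_\square c(\square)$. The boson--fermion correspondence gives
\begin{equation}\label{BF}
[w^n]\,\Gamma_\omega(w)=(\omega-1)\,\widehat{\omega^{\sH-1/2}\sS^n},\qquad n>0 .
\end{equation}

\begin{lem}\label{iso}
The map $\Phi$ is well defined and bijective.
\end{lem}

\begin{proof}
The core--quotient bijection \cite[\S2.7]{JK} identifies $\Lambda$ with a sum of copies of $\Lambda^{\otimes r}$, one for each core. For fixed $k>0$, the operators $\widehat{\omega^{\sH-1/2}\sS^{rk}}$, $\omega\in\mu_r$, are the finite Fourier transforms of the $k$-th power sums of the $r$ factors. So these operators commute, and $\Lambda$ is free over the polynomial ring they generate, with basis the Schur functions of the cores. For $\omega=1$ they are the $p_{rk}$. For $\omega\ne1$ they preserve $\Lambda'$, by \eqref{BF}. Since $\Lambda=\Lambda'[p_r,p_{2r},\dots]$, the lemma follows.
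\end{proof}

Introduce a variable $t$, with $\deg t=1$, $\deg p_k=k/r$, $\deg\sS=1/r$ and $\deg\sH=0$. Put
$$\Omega=\exp\Big(\frac{\theta p_r}{rt}\Big),\qquad \sT_n=\frac{t\,\widehat{(-t\sH)^{n+1}}}{(n+1)!}\quad(n\ge0).$$
With $\mathcal S(z)=\sinh(z/2)/(z/2)$, define for $n\in\frac1r\Z$
$$\mathsf A_n=\sum_{j\ge0}n(n-1)\cdots(n-j+1)\;[z^j]\;\mathcal S(rz)^{n-j}\,e^{z\sH/2}\,\sS^{r(n-j)}\,e^{z\sH/2}.$$
The next lemma is a version of the dressing operators of \cite{OP2,Jo}.

\begin{lem}\label{dress}
There is a $\C[t]$-linear automorphism $\sG$ of $\Lambda[t]$, of degree zero, such that $\sG-1$ lowers the energy and:
\begin{enumerate}[1)]
\item $\sG s_\lambda=s_\lambda$ for every $r$-core $\lambda$;
\item for $\omega\in\mu_r$ and $k\ge1$,
$$\Omega^{-1}\,\widehat{\omega^{\sH-1/2}(\theta t\sH)^k}\;\Omega=\sG\,\widehat{\omega^{\sH-1/2}\sS^{rk}}\,\sG^{-1}+\mathrm{const}\cdot t^k;$$
\item at $\theta t=1$, we have $\widehat{\mathsf A}_{k/r}=\sG p_k\sG^{-1}$ for $k>0$, $r\nmid k$.
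\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathsf L=\sS^r+\theta t\sH$. Choose polynomials $w_j$ with $w_0=1$ and
$$w_{j+1}(h)-w_{j+1}(h-r)=\theta h\,w_j(h).$$
Then $\mathsf g=\sum_jt^jw_j(\sH)\sS^{-rj}$ satisfies $\mathsf g\,\sS^r\mathsf g^{-1}=\mathsf L$. Put $\sG=\exp\widehat{\log\mathsf g}$. The operator $\widehat{\log\mathsf g}$ removes rim hooks of length divisible by $r$, which proves 1).

Conjugation by $\Omega$ takes $\theta t\sH$ to $\mathsf L$, and $\omega^{\sH-1/2}$ commutes with $\sS^r$ and $\mathsf g$. This proves 2) up to a scalar, which has degree $k$.

Now let $\theta t=1$. From $[\sH,\sS^r]=r\sS^r$ we get
$$e^{z\mathsf L}=e^{z\sH/2}\exp\big(z\mathcal S(rz)\sS^r\big)e^{z\sH/2}.$$
So $\mathsf A_n=\mathsf L^n=\mathsf g\,\sS^{rn}\mathsf g^{-1}$ for positive integers $n$. Both $\mathsf A_n$ and $\mathsf g\,\sS^{rn}\mathsf g^{-1}$ have the form $\sum_jP_j(n,\sH)\sS^{r(n-j)}$ with polynomials $P_j$. Hence they agree for all $n\in\frac1r\Z$. For $n\notin\Z$ no scalar appears on passing to $\Lambda$, because $\mathsf g$ involves only powers of $\sS^r$.
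\end{proof}

\subsection{Toric resolutions}

The singularity $\C^3/\mu_r$ is given by the cone $(e_1,e_2,e_3)$ in the lattice $\mathbb L=\Z^3+\Z\cdot\frac1r(b,-b,1)$. We write $z_1,z_2,z_3$ for the coordinates and $D_1,D_2,D_3$ for the toric divisors. For $k\ge1$, let $v_k\in\mathbb L$ be the point with third coordinate $k/r$ and first two coordinates in $(0,1]$. Its divisor $E_k$ has discrepancy
$$a_k=k/r\quad\text{if }r\nmid k,\qquad a_k=k/r+1\quad\text{if }r\mid k .$$

\begin{lem}\label{res}
For every $K\ge2$ there is a projective toric resolution $W\to\C^3/\mu_r$, an isomorphism away from the origin, with $-K_W$ nef. Its new rays are $v_k$, for $k$ in a finite set $\cK$, and $(e_1,e_2,v_1)$ is one of its cones. Moreover:
\begin{enumerate}[1)]
\item if $r=1$, then $\cK=\{1,\dots,K\}$;
\item if $r>1$, then $\cK$ contains no multiple of $r$, it contains every other $k\le K$, and $-K_W\sim D_3$.
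\end{enumerate}
\end{lem}

\begin{proof}
For $r=1$, subdivide successively at $v_k=(1,1,k)$. The wall relations are
\begin{gather*}
e_1+e_2+kv_{k+1}=(k+1)v_k,\qquad v_{k-1}+v_{k+1}=2v_k,\\
v_{K-1}+e_3=v_K,\qquad e_1+e_2+Ke_3=v_K .
\end{gather*}
Their anticanonical degrees are $1$, $0$, $1$ and $K+1$.

For $r>1$, consider the plane $\Pi$ on which the first two coordinates add up to $1$. Its lattice points in the interior of the cone are the $v_k$ with $r\nmid k$. Fix $M\gg0$. For $0<i<r$, choose $u_i\in\Pi\cap\mathbb L$ with first coordinate $i/r$ and third coordinate within $1$ of $Mi(r-i)$. Put $u_0=e_2$ and $u_r=e_1$. The $u_i$ are the vertices of a convex polygon containing the required $v_k$. Choose a regular unimodular triangulation of it.

Take the cones over the triangles, together with the cones $(u_i,u_{i+1},e_3)$. All have determinant $\pm1/r$, so they are smooth. This fan is a regular refinement of the fan over the outer faces of the convex hull of $0,e_3,u_0,\dots,u_r$, and all its ray generators lie on those faces. Hence the morphism is projective and $-K_W$ is nef. The triangle on the edge $e_1e_2$ is unimodular, so its third vertex is $v_1$. Finally, the integral linear function defining $\Pi$ gives $D_1+D_2+\sum E_k\sim0$.
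\end{proof}

\begin{defn}
A \emph{local datum} $a$, in either theory, is a monomial in the $\varpi_n$ together with one of the following:
\begin{enumerate}[1)]
\item a monomial in $\cA$ (for pairs) or in $\Lambda'$ (for maps);
\item a resolution $W$ as in Lemma \ref{res} and a vector $m=(m_k)_{k\in\cK}$ of integers.
\end{enumerate}
We set $\deg\varpi_n=n+2$, $\deg[\lambda]=|\lambda|/r$, $\deg\ch^\omega_k=k$ and $\deg m=\sum a_km_k$.
\end{defn}

If $\cQ$ has a chart at $x$ modelled on $[\C^3/\mu_r]$, we write $Z(\cQ;a)$ for the series with $a$ inserted at $x$. In case 2) this means that we resolve $x$ by $W$ and use the curve class $(\beta,m)$, which lies over $\beta$ and has degree $m_k$ on $E_k$. We extend the notation linearly in $a$.

\subsection{Three caps}

The torus $\bT=\{(y,y^{-1},y')\}\subset(\C^*)^3$ contains $\mu_r$. We write its tangent weights on $\C^3$ as $t,-t,s/r$. We call the $z_3$-axis simply the \emph{axis}. Its fixed point over the origin is denoted by $o$, and the class $\pt$ is lifted to $o$. We complete the axis in three ways, by adding a ray. The divisor of the new ray is the relative divisor.

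\begin{enumerate}[1)]
\item The \emph{smooth cap} $U$ has the extra cone $(e_1,e_2,-\frac1r(b,-b,1))$. It is the total space of $L\oplus L^{-1}$ over $\Pj(1,r)$, with $\deg L=b/r$. The relative divisor is $\C^2$, with weights $\pm t'$, where $t'=t-bs/r$.
\item The \emph{flat cap} $U^\flat=[\C^2\times\Pj^1/\mu_r]$ has the extra cone $(e_1,e_2,-e_3)$. It is the total space of $L\oplus L^{-1}$ over $[\Pj^1/\mu_r]$, where now $L$ is the flat bundle $\varrho^b$. We use it only for stable maps.
\item For $N\equiv1\bmod r$, the weighted projective stack $\Pj_N$ has the complete fan on $e_1,e_2,e_3,-v_N$. We call its relative divisor $E$.
\end{enumerate}
Degrees are normalized so that the axis has degree $1$. On $\Pj_N$ the degree of a curve $C$ is $N\,E\cdot C$. On $U^\flat$ contact orders are measured on the coarse $\Pj^1$, and they determine the twisted sectors.

\begin{lem}\label{vertex}
In each theory there are series $V_\nu(a)$, indexed by partitions and with coefficients in $\C(t,s)$, with the following property. Let $\cQ$ be one of the caps and $\eta$ an equivariant relative condition of degree $d$. Assume $d<N/r$ if $\cQ=\Pj_N$. Then
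$$Z(\cQ;a\,|\,\eta)=\sum_{|\nu|\le d}R^\cQ_{\eta\nu}\,V_\nu(a),$$
where $R^\cQ_{\eta\nu}$ does not depend on $a$.
\end{lem}

\begin{proof}
We use virtual localization \cite{GP,GV}. In $U$ and $U^\flat$ the axis is the only complete invariant curve. In $\Pj_N$, an irreducible curve $C$ through the origin, other than the axis, is not contained in both $D_1$ and $D_2$. So for $i=1$ or $2$ we have $E\cdot C\ge D_i\cdot C\ge1/r$, and $C$ has degree at least $N/r$.

In every case a fixed pair or map therefore has three parts. There is an inner part over the origin, a leg along the open orbit of the axis, and an outer part, which includes the expanded components. The leg is given by a partition $\nu$ with $|\nu|\le d$. For pairs this is a monomial ideal, and for maps it lists the degrees of totally ramified covers of the axis.

For fixed $\nu$, the inner and outer parts vary independently. So the fixed locus is a product, up to the usual automorphism and gluing factors for maps, which are attached to the leg or to one of its ends. The leg has no fixed deformations or obstructions, and the nodes at its ends have nonzero smoothing weights. The fixed obstruction theory thus splits as a direct sum. One sees this from the Mayer--Vietoris sequence for pairs, as in \cite{PT2}, and from the normalization sequence for maps.

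Let $V_\nu(a)$ be the total contribution of the fixed objects on the unexpanded cap $U$ with leg $\nu$. Compare a fixed object on $\cQ$ with the object on $U$ having the same inner part and leg. By the same sequences, the difference of their virtual tangent classes depends only on the leg and the outer part. (For a cover $f$ of the axis, use the fixed point formula for $\chi(f^*T)$, which has one term from each end.) The same is true of the differences in $\chi(F)$, $\mathsf n(F)$, the genus and the anticanonical degree. The insertions in $a$ do not see the outer part, and $\eta$ does not see the inner part. Integrating over the outer part gives $R^\cQ_{\eta\nu}$.
\end{proof}

On $U$, a partition $\mu$ defines a relative condition in both theories. For pairs we use the Nakajima class as normalized in \cite{MOOP}. Its restrictions to the monomial ideals satisfy \cite{Va}
\begin{equation}\label{nak}
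\sum_\mu (t')^{\ell(\mu)}\,\mu|_\nu\;p_\mu=\prod_{\square\in\nu}\big(h(\square)\,t'\big)\cdot s_\nu ,
\end{equation}
where the monomial $z_1^iz_2^j$ is a box of content $i-j$.

\begin{defn}
The \emph{cap vectors} of a local datum are
\begin{align*}
\sC_\PT(a)&=q^{b\sF/r}\sum_\mu(t')^{\ell(\mu)}\,Z_\PT(U;a\,|\,\mu)\,p_\mu,\\
\sC_\GW(a)&=e^{-\hbar b\sF/r}\sum_\mu(t')^{\ell(\mu)}\,\hbar^{\ell(\mu)-|\mu|}\,Z_\GW(U;a\,|\,\mu)\,p_\mu .
\end{align*}
\end{defn}

The subtorus $y'=1$ already has proper fixed loci on these moduli spaces. So the coefficients of the cap vectors are regular at $s=0$.

\section{The cap vectors of the orbifold}

Let $\ell_0(\mu)$ be the number of parts of $\mu$ divisible by $r$, and let $\epsilon_\mu=\prod_i\epsilon_{\mu_i}$. For a datum without a resolution we put $m=0$.

\subsection{The flat cap and the lattice}

\begin{lem}\label{flat}
Let $\langle a\,|\,\mu\rangle^\flat_g$ be the relative invariants of $U^\flat$. Then
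$$\sC_\GW(a)=\sum_{g,\mu}(-1)^{g-1}\,\hbar^{\,2g-2+\ell(\mu)+|\mu|/r-\deg m}\;\epsilon_\mu\,t^{\ell_0(\mu)}\,\langle a\,|\,\mu\rangle^\flat_g\;p_\mu .$$
\end{lem}

\begin{proof}
By Lemma \ref{vertex} it suffices to compare the legs and outer parts of $U$ and $U^\flat$, with the origin unresolved. Take a leg $\nu$ and a rubber curve of holomorphic Euler characteristic $\chi_\infty$. Put $n=\ell(\nu)+\ell(\mu)-2\chi_\infty$.

The factors tangent to the axis are the same for both caps, since relative invariants are unchanged by a root construction along the relative divisor \cite{AF}. The rubber integral of $1/(-s-\psi)$ is a double Hurwitz number, and with its gluing factor it acts on $p_\nu$ as $(-\sF/s)^n/n!$; see \cite{LLZ}.

We compute the factors from $L\oplus L^{-1}$. On $U$, for a cover $f$ of degree $l$, the space $H^0(f^*L)$ has weights $t'+js/l$ with $0\le j\le lb/r$. The space $H^1(f^*L^{-1})$ has the negatives of those with $0<j<lb/r$. So the cover contributes $\epsilon_l/t'$ if $r\nmid l$, and $-\epsilon_l/(tt')$ if $r\mid l$. The latter also holds for $r=1$. By Mumford's relation, the nodes and the rubber contribute $(-t'^2)^{\ell(\nu)-\chi_\infty}$.

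On $U^\flat$, a cover and its node together contribute $1$. By the orbifold Mumford relation \cite{BGP}, the rubber contributes $t^{-\chi(L)}(-t)^{-\chi(L^{-1})}$. Writing $\langle\cdot\rangle$ for the fractional part, Riemann--Roch gives
$$\chi(L^{\pm1})=\chi_\infty-\sum_i\langle\pm\nu_ib/r\rangle-\sum_j\langle\mp\mu_jb/r\rangle .$$
Thus the normal factors are $(-1)^{\ell(\nu)-\chi_\infty}\epsilon_\nu(-t)^{-\ell_0(\nu)}$ times
$$(t')^{\,n-\ell(\mu)}\ \text{ for }U,\qquad \epsilon_\mu\,t^{\,n-\ell_0(\mu)}\ \text{ for }U^\flat .$$

Attaching the rubber raises $g$ by $\ell(\nu)-\chi_\infty$, and raises $2g-2+\ell$ by $n$. So there is a vector $\mathsf V$ such that the sum in the definition of $\sC_\GW(a)$ is $e^{-\hbar t'\sF/s}\,\mathsf V$, while the sum in the lemma is $e^{-\hbar t\sF/s}\,\mathsf V$. Now use $t-t'=bs/r$.
\end{proof}

Define $\pi_l=p_l$ if $r\nmid l$ and $\pi_l=tp_l$ if $r\mid l$, so that $\deg\pi_l=a_l$. The graded ring
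$$\cR=\C[t,\pi_1,\pi_2,\dots]\subset\Lambda[t]$$
will control the non-equivariant limit.

\begin{lem}\label{lattice}
For every local datum, $\Omega^{-1}\sC_\GW(a)$ is a homogeneous element of degree $\deg a$ of $\cR[s]$, with coefficients in $\C((\hbar))$.
\end{lem}

\begin{proof}
We use Lemma \ref{flat} and treat each connected component of the domain separately. The flat cap, resolved or not, is proper over $\C^2/\mu_r$, and a connected curve lies over a single point. After subtracting the degree of the insertions, its virtual dimension is
$$|\mu|/r+\ell_0(\mu)-\deg a=\deg\pi_\mu-\deg a .$$

Suppose the component has an insertion, or has $m\ne0$, or has a part of $\mu$ not divisible by $r$. Then the integral is supported over the origin. It is therefore a polynomial in $t,s$ of degree $\deg a-\deg\pi_\mu$.

Otherwise, push the virtual class forward to $\C^2/\mu_r$. Its dimension $\deg\pi_\mu$ exceeds $2$ unless $\mu=(r)$. In that case the push-forward is a multiple of the fundamental class. The multiple can be read off away from the origin, where the curves are fibres of $\C^2\times\Pj^1\to\C^2$. It is $1$ in genus zero and $0$ in higher genus. Since $\int_{\C^2/\mu_r}1=-1/(rt^2)$, these components contribute the factor $\Omega$.
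\end{proof}

\subsection{Stable pairs}

In the rest of this section we set $s=0$. A \emph{lift} of a homogeneous combination $a$ of local data is a combination $\tilde a$ of the same degree, with coefficients polynomial in $t$, which equals $a$ at $t=0$.

We need the following vanishing from \cite{MPT}. When the weights on $\C^2$ are opposite, stable pairs on $\C^2\times\Pj^1$ relative to fibres, and on its rubber, contribute only if $\chi(F)$ equals the degree. The corresponding statement at the orbifold point is proved by a calculation modelled on \cite{MO}.

\begin{lem}\label{CM}
For a datum without a resolution, the only fixed pairs contributing to $\sC_\PT(a)$ are the structure sheaves of the monomial thickenings $C_\nu$ of the axis.
\end{lem}

\begin{proof}
Localize with respect to $(\C^*)^3$, and then restrict to $\bT$. The rubber does not contribute. On $\C^3$ the fixed pairs with one leg are isolated \cite{PT2}. They have the form $F=\bigoplus_kM_kz_3^k$, where the $M_k\subset\C[z_1,z_2]/I_\nu$ are increasing monomial submodules, equal to the whole ring for $k\ge0$.

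Let $y,y^{-1},y'$ now denote the $\bT$-characters of the coordinate functions. Let $G_k(y)$ be the character of $M_k/M_{k-1}$, and put $G=\sum_kG_k\,y'^k$. A bar denotes the dual. The virtual tangent character on $\C^3$ is
$$\frac{G+\bar G-(1-y)(1-y^{-1})G\bar G}{1-y'},$$
expanded in ascending powers of $y'$. Let $\sum_kP_k\,y'^k$ be the coefficient of $y^0$ in the numerator. Then $P_k=P_{-k}$. Also $\sum P_k=0$, because the tangent space to the Hilbert scheme at a monomial ideal has only the weights $y^{\pm h(\square)}$. So the trivial character has multiplicity
$$\sum_{k\le0}P_k=\tfrac12P_0=-\tfrac12\sum_{k<0}\big\|(1-y)G_k\big\|^2,$$
where $\|\cdot\|^2$ is the sum of squares of the coefficients. The terms with $G_0$ cancel because $G_0$ is itself the character of a monomial quotient.

This multiplicity is negative unless $M_{-1}=0$. As $\mu_r\subset\bT$, it is unchanged by passing to $\mu_r$-invariants. The leg has no trivial $\bT$-weights. Hence the contribution vanishes on $\bT$ unless $M_{-1}=0$.
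\end{proof}

\begin{prop}\label{capPT}
Every homogeneous $A\in\cA$ has a lift with $\sC_\PT(\tilde A)=\Omega\,\sG\,\Phi(A)$.
\end{prop}

\begin{proof}
We start with $A=[\lambda]$. The core of the pair $\Ou_{C_\nu}$ is the $r$-core of $\nu$. Its push-forward to the axis is $\bigoplus_\square L^{-c(\square)}$. Therefore
$$(-1)^{\chi}=\prod_\square(-\epsilon_{-c(\square)}),\qquad\mathsf n=-\frac br\,c(\nu),$$
and $q^{\mathsf n}$ cancels against $q^{b\sF/r}$. The virtual tangent space is the cohomology of $\bigoplus_\square(L^{h(\square)}\oplus L^{-h(\square)})$ on the axis. A hook of length $h$ gives the Euler class
$$(ht)^{1+\lfloor hb/r\rfloor}(-ht)^{1+\lfloor-hb/r\rfloor},$$
which is $\epsilon_hht$ if $r\nmid h$ and $-\epsilon_h(ht)^2$ if $r\mid h$. Let $w(\nu)$ be the number of hook lengths divisible by $r$, and extend $\sigma$ by
$$\sigma(\nu)=(-1)^{w(\nu)}\prod_\square\big(-\epsilon_{h(\square)}\epsilon_{-c(\square)}\big).$$
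By \eqref{nak} and Lemma \ref{CM},
$$\sC_\PT([\lambda])=\sum_{\operatorname{core}\nu=\lambda}\sigma(\nu)\prod_{r\mid h(\square)}\frac1{h(\square)\,t}\;s_\nu .$$

We claim that adding a rim hook of length $r$ and height $\mathrm{ht}$ multiplies $\sigma$ by $\theta(-1)^{\mathrm{ht}}$. Put $l_i=\nu_i+n-i$ for $1\le i\le n$, with $n$ large. The multiset of hook lengths is the union of the sets $\{1,\dots,l_i\}$, with the differences $l_i-l_j$ for $i<j$ removed. Adding the rim hook replaces one $l_i=l$ by $l+r$, passing $\mathrm{ht}$ of the others. The new boxes have contents $j-n$ for $l<j\le l+r$. We have $\epsilon_{h+r}=\theta\epsilon_h$, and $\epsilon_{r-h}=-\theta\epsilon_h$ for $0<h<r$. So $\sigma$ is multiplied by
$$(-1)^{r+1+\mathrm{ht}}\,\theta^{n-1}\prod_{j=l+1}^{l+r}\epsilon_j\epsilon_{n-j}.$$
Since $\sum_j(\lfloor jb/r\rfloor+\lfloor(n-j)b/r\rfloor)=nb-(r-1)$, the claim follows.

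The Murnaghan--Nakayama rule and the hook formula for the $r$-quotient give
$$\frac{p_r^w}{r^ww!}\,s_\lambda=\sum_\nu\operatorname{sgn}(\nu/\lambda)\prod_{r\mid h(\square)}\frac1{h(\square)}\;s_\nu .$$
Here $\nu$ has core $\lambda$ and $w(\nu)=w$, and the sign is the product of the $(-1)^{\mathrm{ht}}$ over a decomposition into rim hooks. Hence
$$\sC_\PT([\lambda])=\sigma(\lambda)\,\Omega s_\lambda=\Omega\,\sG\,\Phi([\lambda]).$$

Now put $y=\omega e^{-t}$. At $C_\nu$, the total twisted Chern character is
\begin{equation}\label{chern}
1-(1-y)(1-y^{-1})\sum_{\square\in\nu}y^{c(\square)},
\end{equation}
which is the eigenvalue of $1+(y-1)\widehat{y^{\sH-1/2}}$ on $s_\nu$. So $\ch_k^\omega$ acts as
$$\frac{\omega-1}{k!}\,\widehat{\omega^{\sH-1/2}(-t\sH)^k},$$
plus a combination of the identity and the same operators for smaller $k$, multiplied by positive powers of $t$. By Lemma \ref{dress} 2) and \eqref{BF}, a suitable lift of $\ch_k^\omega$ acts as the conjugate by $\Omega\sG$ of $\frac{(-\theta)^k}{k!}[w^{rk}]\Gamma_\omega(w)$. This proves the proposition.
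\end{proof}

\subsection{Stable maps}

We use Johnson's operator formula for the orbifold line \cite{Jo}, in its non-equivariant relative form \cite[\S4]{HJK}. In our notation it states that, for $r\nmid k_i$,
\begin{equation}\label{johnson}
\sum_\mu\Big\langle\prod_{i=1}^nrc_{k_i}\,\tau_{\lfloor k_i/r\rfloor}(\one_{k_i/r})\,\Big|\,\mu\Big\rangle^{\bullet}p_\mu=e^{p_r/r}\,\widehat{\mathsf A}_{k_1/r}\cdots\widehat{\mathsf A}_{k_n/r}\cdot1 .
\end{equation}
The brackets are the disconnected invariants of $\Pj(1,r)$ relative to $\infty$, with contracted marked components allowed. The genus is fixed by the condition
$$2g-2+n+\ell(\mu)=j,\qquad\text{where } j=\Big(\sum_ik_i-|\mu|\Big)\Big/r .$$

\begin{prop}\label{capGW}
Every homogeneous $f\in\Lambda'$ has a lift with $\sC_\GW(\tilde f)=\Omega\,\sG f$.
\end{prop}

\begin{proof}
Take $f=p_{k_1}\cdots p_{k_n}$. A contracted component with twisted markings contributes a positive power of $t$. So allowing such components amounts to choosing a lift.

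At $s=0$ the theory of $U^\flat$ localizes to the axis. By the orbifold Mumford relation, its invariants are those of the axis multiplied by $t^{-\chi(L)}(-t)^{-\chi(L^{-1})}$. Riemann--Roch gives
\begin{align*}
-\chi(L)-\chi(L^{-1})&=j-\ell_0(\mu),\\
-\chi(L^{-1})&=g-1-\sum_i\lfloor-k_ib/r\rfloor-\sum_i\lfloor\mu_ib/r\rfloor-bj .
\end{align*}
Insert this and \eqref{pk} in Lemma \ref{flat}. The powers of $\hbar$ cancel, and so do all signs except $\theta^j$. Thus $\sC_\GW(\tilde f)$ is the left side of \eqref{johnson} with each term multiplied by $(\theta t)^j$. By Lemma \ref{dress} 3) and homogeneity, this is $\Omega\sG f$.
\end{proof}

\subsection{Descendants of a point}

\begin{lem}\label{stat}
In each theory $\varpi_n$ has a lift such that $\sC(\tilde\varpi_n\,a)=\sT_n\,\sC(a)$ for every local datum $a$.
\end{lem}

\begin{proof}
At $s=0$ the axis is fixed pointwise, so the point can be moved along it. Degenerate $U$ to the normal cone of the relative divisor, and move the point to the new component $\C^2\times\Pj^1$. Then $\varpi_n$ acts by an operator independent of $a$.

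For pairs, only the minimal Euler characteristic contributes. By \eqref{chern} with $\omega=1$, the operator is the degree $n+2$ part of $(e^{t/2}-e^{-t/2})\widehat{e^{-t\sH}}$. This is $\sT_n$ plus multiples of $t^{2i}\sT_{n-2i}$, $i>0$.

For maps, apply Mumford's relation and the completed cycle formula of \cite{OP}. They show that $\tau_n(\pt)$ acts as $-t^2(\hbar t)^n\widehat{\sH^{n+1}}/(n+1)!$ plus a scalar. So $\varpi_n$ acts as $\sT_n+\mathrm{const}\cdot t^{n+2}$.
\end{proof}

By Lemma \ref{dress} 2), there are constants $c\ne0$ and $c'$ with
\begin{equation}\label{Tn}
\sT_n\,\Omega\sG=\Omega\sG\,\big(c\,\pi_{r(n+1)}+c't^{n+2}\big).
\end{equation}
Together with Lemma \ref{iso} and Propositions \ref{capPT} and \ref{capGW}, this gives the following.

\begin{cor}\label{allspan}
In each theory, the cap vectors of data without a resolution span $\Omega\Lambda$ over $\C(t)$ at $s=0$.
\end{cor}

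\section{The cap vectors of a resolution}

Fix $W$ as in Lemma \ref{res}, and let $\kk=\C(q^{1/2r})\subset\C((\hbar))$.

\begin{prop}\label{fm}
For every $m$ there is a homogeneous $f_m\in\cR[s]\otimes\kk$, of degree $\deg m$, with
$$\sC_\PT(m)=\sC_\GW(m)=\Omega f_m .$$
If $r>1$, then $f_m\in\Lambda'\otimes\kk$.
\end{prop}

\begin{proof}
The resolved smooth cap is a nonsingular toric 3-fold, relative to a plane at the end of an edge. Its series are assembled from capped vertices and edges. These satisfy the equivariant relative correspondence, by \cite{MOOP} and, for pairs, \cite{MPT}. Thus
$$Z_\PT(U;m\,|\,\mu)\doteq\hbar^{\ell(\mu)-|\mu|}Z_\GW(U;m\,|\,\mu).$$
The first claim now follows from Lemma \ref{lattice}.

Let $r>1$. By Lemma \ref{res}, $D_3$ has nonnegative degree on every complete curve in the resolved flat cap. This degree is $(|\mu|-\sum km_k)/r$. So every monomial $\pi_\mu$ of $f_m$ satisfies
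$$\deg m\le|\mu|/r\le\deg\pi_\mu\le\deg m .$$
Equality forces $\ell_0(\mu)=0$ and leaves no room for powers of $t$ or $s$.
\end{proof}

Let $\bar f_m$ be the image of $f_m$ in $\kk[\pi_1,\pi_2,\dots]$, modulo $t$ and $s$.

\begin{prop}\label{span}
If $K\ge r\delta$, the $\bar f_m$ with $\deg m=\delta$ span the degree $\delta$ part of $\kk[\pi_l:l\in\cK]$.
\end{prop}

\begin{proof}
We may extend scalars to $\C((\hbar))$ and work with stable maps to the resolved flat cap. Introduce variables $Q_k$ of degree $a_k$, $k\in\cK$. Let
$$w_l=\epsilon_l\sum_mQ^m\,\langle m\,|\,(l)\rangle^{\flat,\mathrm{conn}}_0$$
be the series of connected genus zero invariants with one relative point. Let $\bar w_l$ be its part of degree $a_l$ in the $Q_k$.

\textbf{Step 1.} \emph{It suffices to show that the $\bar w_l$, for $l\in\cK$ and $l\le K$, are algebraically independent.}

Put $\mathcal F=\sum_mQ^m\bar f_m$, and rescale each $\pi_l$ by $\hbar$ if $r=1$. By Lemmas \ref{flat} and \ref{lattice}, a connected curve of genus $g$ with $\ell$ relative points enters $\log\mathcal F$ with the factor $(-1)^{g-1}\hbar^{2g-2+\ell}$. Therefore
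$$\mathcal F^{-1}\prod_i\Big(-\hbar\frac\partial{\partial\pi_{l_i}}\Big)\mathcal F\,\Big|_{\pi=0}=\prod_i\bar w_{l_i}+O(\hbar).$$
If the $\bar f_m$ do not span, a nonzero combination of the left sides vanishes. Its lowest order term in $\hbar$ is a nontrivial polynomial relation among the $\bar w_l$.

\textbf{Step 2.} \emph{Localization.}

The point $o\in W$ is given by the cone $(e_1,e_2,v_1)$. We have $E_1|_o=s$, and the weights $D_1|_o$, $D_2|_o$ involve $t$. The other toric divisors restrict to zero. Let
$$J_o(Q,z)=1+\sum_{\beta\ne0}Q^\beta\Big\langle\frac{[o]}{z(z-\psi)}\Big\rangle^W_{0,\beta},\qquad Q^\beta=\prod_kQ_k^{E_k\cdot\beta},$$
be the restriction to $o$ of the small $J$-function. The genus zero fixed maps with a single leg of degree $l$ and no rubber contribute a nonzero multiple of
$$V_l=Q_1^l\,J_o(Q,s/l).$$
Any other fixed map contributing to $w_l$ has a connected rubber curve, to which at least two such pieces of smaller degree are attached. So $w_l$ is a nonzero multiple of $V_l$ plus a polynomial in $V_1,\dots,V_{l-1}$, with coefficients in $\C(t,s)$.

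\textbf{Step 3.} \emph{The mirror theorem.}

Let $D$ run over the toric divisors of $W$ and $\beta$ over the effective classes. Put
$$I(y,z)=\sum_\beta y^\beta\prod_D\frac{\prod_{j\le0}(D+jz)}{\prod_{j\le D\cdot\beta}(D+jz)},\qquad y^\beta=\prod_ky_k^{E_k\cdot\beta}.$$
Every nonzero $\beta$ has negative degree on some $D$, and $-K_W$ is nef. So the coefficient of $1/z$ comes from classes with $K_W\cdot\beta=0$ that are negative on exactly one toric divisor. That divisor cannot be $D_1$, $D_2$ or $D_3$, since the $e_i$ span extremal rays. Thus
$$I=1+\frac1z\sum_kg_k(y)E_k+O(z^{-2}),\qquad\deg g_k=0 .$$
The equivariant toric mirror theorem \cite{Gi,CCIT} states that $I(y,z)=e^{\sum g_kE_k/z}J(Q,z)$ under the invertible substitution $Q_k=y_ke^{g_k(y)}$. Restricting to $o$ and setting $z=s/l$, we get
$$V_l=y_1^l\,I(y,s/l)|_o .$$

Write $y_1^ly^\beta=y^m$. The factor of $E_k$ vanishes exactly when $m_k<0$. For $k=1$ this uses $E_1|_o=lz$. The factor of $D_3$ vanishes exactly when $D_3\cdot\beta=(l-\sum km_k)/r$ is negative. The factors of $D_1$ and $D_2$ are finite and nonzero. So $V_l$ is a polynomial in $y$ whose monomials satisfy $\sum km_k\le l$.

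If $l\in\cK$, the monomial $y_l$ occurs. It comes from the relation expressing $v_l$ in the basis $e_1,e_2,v_1$. This class is effective, since it is nonnegative on all toric divisors that miss $o$.

Consequently $\bar w_l$ is a nonzero multiple of $y_l$ plus a polynomial in the $y_k$ with $k<l$. Such polynomials are algebraically independent.
\end{proof}

\begin{cor}\label{gen}
Set $s=0$. Let $f\in\cR$ be homogeneous of degree $\delta\le K/r$. Then $\Omega f$ is a finite $\kk[t]$-linear combination of the vectors $\sT_{n_1}\cdots\sT_{n_j}\,\Omega f_m$. No operators $\sT_n$ are needed if $r=1$, or if $f\in\Lambda'$.
\end{cor}

\begin{proof}
For $r=1$, use Proposition \ref{span} and induction on $\delta$. For $r>1$, Propositions \ref{fm} and \ref{span} show that the $f_m$ span $\Lambda'\otimes\kk$ in degrees at most $\delta$. By Lemmas \ref{lattice} and \ref{stat}, the element $\Omega^{-1}\prod_i\sT_{n_i}\,\Omega f_m$ lies in $\cR\otimes\kk$. By \eqref{Tn}, its part of highest energy is a nonzero multiple of $f_m\prod_i\pi_{r(n_i+1)}$. These products generate $\cR\otimes\kk$ over $\kk[t]$ in degrees at most $\delta$. We conclude by induction on the energy of $f$.
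\end{proof}

\section{Degeneration and the resolution formula}

Fix $\cX$, the point $x$, the class $\beta$, and the insertions $B$ other than the local datum at $x$.

\subsection{The degeneration}

\begin{prop}\label{degen}
There are coordinates at $x$ and an integer $N$ with the following property. In each theory there are finitely many relative conditions $\eta$, of degree less than $N/r$, and series $O_\eta$, such that for every local datum $a$
$$Z(\cX;B\,a)_\beta=\sum_\eta O_\eta\;Z(\Pj_N;a\,|\,\eta)\big|_{t=s=0}.$$
\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{Coordinates.} Let $H$ be ample on $X$. For $n\gg0$, let $\Sigma$ be a general member of $|-K_\cX+nH|$ through $x$. The curves of $H$-degree at most $H\cdot\beta$ form a bounded family, and the number of conditions that any one of them imposes on $\Sigma$ tends to infinity uniformly with $n$. So $\Sigma$ contains none of them.

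On the index one cover at $x$, the equation of $\Sigma$ has weight $1$ and nonzero linear part. Call it $z_3$, and complete it to semi-invariant coordinates $z_1,z_2,z_3$. They define an \'etale map from a neighbourhood of $x$ to $[\C^3/\mu_r]$, with $x$ the only point over the origin. Toric modifications over the origin can now be carried over to $\cX$.

\textbf{Step 2.} \emph{The family.} Choose $N\equiv1\bmod r$ with $N>r^2\,\Sigma\cdot\beta$. Modify $\cX\times\mathbb A^1$ at $(x,0)$ by the star subdivision at $(v_N,1)\in\mathbb L\oplus\Z$, and take the associated smooth stack. This is a projective simple degeneration in the sense of \cite{Zh}. Its central fibre is
$$\widetilde\cX\cup_E\Pj_N,$$
where $\widetilde\cX$ is the weighted blow-up with ray $v_N$. The cone $(e_1,e_2,e_3,(v_N,1))$ gives a chart $[\C^3/\mu_r]\times\mathbb A^1$, in which $x$ specializes to the origin of $\Pj_N$. For a datum with a resolution, replace this chart by $W\times\mathbb A^1$. This does not change $\widetilde\cX$ or $E$.

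\textbf{Step 3.} \emph{The degeneration formula.} Apply \cite{AF} for maps, and the cycle version of the formula of \cite{Zh,Lin} for pairs, with the K\"unneth decomposition of the diagonal. The datum $a$ is supported along the section through $x$, so it goes to $\Pj_N$. The classes $\gamma_i$ restrict to zero on $\Pj_N$, and the rest of $B$ is supported at other points. So $B$ goes to $\widetilde\cX$.

By orbifold Riemann--Roch, $\chi(F)-\mathsf n(F)-\frac12c_1\cdot\beta$ is a sum of local terms at the orbifold points. The term at $x$ depends only on the core. Also $c_1\cdot(\beta,m)=c_1\cdot\beta-\deg m$. Thus $a$ affects the weights in \eqref{ZPT} and \eqref{ZGW} by the same factor on $\cX$ and on $\Pj_N$. We obtain the stated formula, with $O_\eta$ independent of $a$.

\textbf{Step 4.} \emph{The degree bound.} Let $\beta'$ be an effective class on $\widetilde\cX$ over $\beta$. The strict transform of $\Sigma$ has class $\Sigma-\frac NrE$. It is nonnegative on every component of a curve of class $\beta'$. For components outside $E$ this follows from Step 1, and for those in $E$ from the ampleness of $-E|_E$. So the degree on the side of $\Pj_N$ is
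$$N\,E\cdot\beta'\le r\,\Sigma\cdot\beta<N/r .\qedhere$$
\end{proof}

\subsection{Transfer of linear relations}

\begin{prop}\label{transfer}
Fix one of the two theories. Suppose that $\sum_ic_i\,\sC(a_i)=0$ at $s=0$, where the sum is finite and $c_i\in\kk[t]$. Then, in the coordinates of Proposition \ref{degen},
$$\sum_ic_i|_{t=0}\;Z(\cX;B\,a_i)_\beta=0 .$$
\end{prop}

\begin{proof}
Let $\sC'(a)$ be the part of $\sC(a)$ of energy less than $N/r$, with $s$ kept as a variable. By Corollary \ref{allspan}, there are data $b_j$ whose vectors $\sC'(b_j)$ form a basis at $s=0$. So the square matrix taking $(V_\nu(a))_{|\nu|<N/r}$ to $\sC'(a)$ is invertible. By Lemma \ref{vertex}, every linear relation among the $\sC'(a)$ then holds among the $Z(\Pj_N;a\,|\,\eta)$. Here we choose equivariant lifts of the $\eta$, which exist because they are classes on smooth projective spaces.

Cramer's rule gives a relation
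$$\Delta\sum_ic_i\,\sC'(a_i)=\sum_j\Delta_j\,\sC'(b_j).$$
The series $\Delta$ and $\Delta_j$ have coefficients regular at $s=0$, and there $\Delta\ne0$ and $\Delta_j=0$. Transfer this relation to $\Pj_N$. As $\Pj_N$ is proper, its invariants are polynomials in $t,s$. We may therefore set $s=0$, divide by $\Delta$, and then set $t=0$. Proposition \ref{degen} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Choose $K$ at least $r$ times the largest degree in $A$. We may then assume that $A$ is homogeneous. By Propositions \ref{capPT} and \ref{capGW}, suitable lifts of $A$ and $\Phi(A)$ have the same cap vector $\Omega\,\sG\,\Phi(A)$ at $s=0$. By Lemma \ref{lattice}, $\sG\,\Phi(A)\in\cR$. Corollary \ref{gen} writes this cap vector as a $\kk[t]$-linear combination of vectors $\prod_j\sT_{n_j}\,\Omega f_m$.

By Lemma \ref{stat} and Proposition \ref{fm}, each of these is the cap vector of a lift of the datum $(\prod_j\varpi_{n_j},W,m)$, in both theories. Apply Proposition \ref{transfer} in each theory. The coefficients are the same, and they depend only on $r,b,A$.

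If $A=[\lambda]$, then $\sG\,\Phi(A)=\sigma(\lambda)s_\lambda\in\Lambda'$, so no $\varpi_n$ occur.
\end{proof}

The same argument applies with $r=1$ to the vector $\prod_j\sT_{n_j}\Omega$. It gives the following.

\begin{cor}\label{nostat}
Let $Y$ be a smooth projective 3-fold. The series $Z(Y;\prod\tau_0(\gamma_i)\prod\varpi_{n_j})_\beta$ is a finite linear combination of series $Z(Y';\prod\tau_0(\gamma_i))_{(\beta,m)}$, where $Y'\to Y$ is a smooth projective modification over one point. The coefficients lie in $\C(q^{1/2})$ and are the same in both theories.
\end{cor}

\section{Curves of negative anticanonical degree}

We recall Pardon's theorem. Let $\cY\to\mathcal B$ be a family of complex 3-folds, not necessarily compact, over a finite simplicial complex. Let $\cZ$ be its space of compact 1-cycles in the fibres. The group $H^*_c(\cZ/\mathcal B)$ is the homology of $\mathcal B$ with coefficients in fibrewise compactly supported cochains on $\cZ$. Both partition functions are defined on this group. They are unchanged by push-forward along open embeddings of families and along maps of bases. Primary insertions are classes on $\cZ$, defined by the universal cycle.

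By \cite[Theorem 1.7]{Pa}, the correspondence $Z_\PT\doteq Z_\GW$ holds for every class with compact support in the open set of cycles whose components all have $c_1\ge0$. We use this to prove the auxiliary result we need.

\begin{prop}\label{smooth}
For every smooth projective 3-fold $Y$,
$$Z_\PT\Big(Y;\prod_i\tau_0(\gamma_i)\Big)_\beta\doteq Z_\GW\Big(Y;\prod_i\tau_0(\gamma_i)\Big)_\beta .$$
\end{prop}

A generic almost complex structure has no curves with $c_1<0$. We choose one adapted to a pencil, as in \cite{DS}, and approximate it by an integrable structure near each cycle. Pardon's graph trick then assembles these approximations into a family.

\begin{proof}
Fix a K\"ahler form $\omega_Y$ in an ample class $H$. Call a curve \emph{small} if its degree is at most $H\cdot\beta$.

\textbf{Step 1.} \emph{Perturbations along a pencil.}

For $n\gg0$, a general pencil in $|nH|$ has no member containing a small curve, by the dimension count in Proposition \ref{degen}. Let $\phi:Y\dashrightarrow\Pj^1$ be its map, and put $e=n\,H\cdot\beta$. By compactness of the Chow variety, there is a compact set $Y_0$, disjoint from the base locus and the critical points, whose interior meets every small curve.

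A \emph{perturbation} is a smooth antilinear bundle map $\xi:\phi^*T\Pj^1\to\ker d\phi$ supported in $Y_0$. It defines an almost complex structure $J_\xi=J+\xi\circ d\phi$. The map $\phi$ is still holomorphic, and the complex structure of its fibres is unchanged. In coordinates $(z,w_1,w_2)$ with $z=\phi$, the $(0,1)$-vectors are spanned by the $\partial_{\bar w_i}$ and $\partial_{\bar z}+\sum\xi_i\partial_{w_i}$, where the $\xi_i$ are the components of $\xi$ up to a constant. So $J_\xi$ is integrable wherever $\xi$ is holomorphic along the fibres.

Fix $\varepsilon>0$ so that, for $\|\xi\|_{C^0}\le\varepsilon$, the form $\omega_Y$ is at least half the area form on every $J_\xi$-complex line. A small $J_\xi$-holomorphic cycle $T$, for any such $\xi$, is called \emph{admissible}. We write $|T|$ for its support. Admissible cycles have bounded area. They satisfy the monotonicity inequality \cite{Si} with uniform constants: the area in a ball of small radius $\rho$ about a point of $|T|$ is at least $c\rho^2$.

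Let $u$ parametrize a component of an admissible cycle. Its image meets the interior of $Y_0$ and lies in no member of the pencil. Otherwise it would be a small $J$-holomorphic curve of an excluded kind. As $u$ is holomorphic near the base locus, $\phi\circ u$ extends to a nonconstant meromorphic function. By positivity of intersections, the degrees of these functions add up to at most $e$.

\textbf{Step 2.} \emph{There are $\xi$ and $\varepsilon'>0$, with $\|\xi\|+\varepsilon'\le\varepsilon$, such that no $J_{\xi'}$ with $\|\xi'-\xi\|_{C^0}\le\varepsilon'$ has a small irreducible curve with $c_1<0$.}

We use the usual transversality argument \cite[Chapter 3]{MS}. A small simple map $u$ has an open set of injective points, mapping to the interior of $Y_0$, at which $d(\phi\circ u)\ne0$. At these points, variations of $\xi$ give all vertical directions, and variations of the complex structure of the domain give the tangent direction. An element of the cokernel of the universal linearization thus vanishes on an open set, and so everywhere. The index is $2c_1\cdot[u]$ in every genus. By the Sard--Smale theorem, a generic $\xi$ has no small irreducible curve with $c_1<0$.

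Suppose that $\xi_j\to\xi$ in $C^0$ and that each $J_{\xi_j}$ has such a curve. By Federer--Fleming compactness, a subsequence converges to a closed integral current with $c_1<0$. By lower semicontinuity of mass, it is semicalibrated by the fundamental form of a $J_\xi$-Hermitian metric. Such a current is a $J_\xi$-holomorphic cycle, by the regularity theorem of De Lellis--Spadaro--Spolaor; see \cite{DW}. One of its components has $c_1<0$, a contradiction.

\textbf{Step 3.} \emph{For every $\delta>0$ there is $\rho>0$ such that, for every admissible $T$ and every disc $\Delta\subset\Pj^1$ of radius $\rho$, the set $|T|\cap\phi^{-1}(\Delta)$ is covered by $e$ balls of radius $\delta$.}

Suppose this fails for cycles $T_j$ and discs of radius $1/j$, whose centres converge to $c\in\Pj^1$. Let $u_j$ parametrize $|T_j|$. Let $L_j(\rho)$ be the length of $u_j$ over the concentric circle of radius $\rho$. Since $\phi\circ u_j$ has degree at most $e$, the Cauchy--Schwarz inequality and the area bound give $\int L_j(\rho)^2\,d\rho/\rho\le C$. So there are regular radii $\rho_j\in[j^{-1},j^{-1/2}]$ with $L_j(\rho_j)\to0$.

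Let $S_j$ be the part of $u_j$ over the disc of radius $\rho_j$. It has at most $e$ boundary circles. A subsequence converges to a closed integral current $S$, supported on the member of the pencil over $c$. We have
$$\int_{S_j}|\bar\partial_Ju_j|^2\le C\int_{S_j}|d(\phi\circ u_j)|^2\longrightarrow0,$$
so $S$ is positive of type $(1,1)$ for $J$. By King's theorem \cite{Ki} it is an effective algebraic cycle. It is small, hence zero.

It follows that $\int_{S_j}\omega_Y\to0$, and so the area of $S_j$ tends to zero. By monotonicity, all points of $S_j$ are within $o(1)$ of its boundary. Thus $S_j$ is covered by $e$ balls of radius $o(1)$, a contradiction.

\textbf{Step 4.} \emph{There is $\delta'>0$ such that every admissible $T$ has a perturbation $\xi_T$, with $\|\xi_T-\xi\|\le\varepsilon'$, which is holomorphic along the fibres on the $\delta'$-neighbourhood of $|T|$.}

Cover $Y_0$ by finitely many charts in which $\phi$ is a coordinate. Choose $\delta$ so small that every set of diameter at most $6e\delta$ meeting $Y_0$ lies in a chart, and that on such a set $\xi$ is within $\varepsilon'$ of the constant section given by any one of its values. Take $\rho$ from Step 3. Choose a partition of unity $\psi_j$ on $\Pj^1$, supported in open discs $\Delta_j$ of radius $\rho$.

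For each $j$, cover $|T|\cap\phi^{-1}(\Delta_j)$ by $e$ balls of radius $\delta$. Let $G$ be a connected component of the union of the concentric open balls of radius $3\delta$. On $G$ approximate $\xi$ by a constant section, and take this section to be zero if $G\not\subset Y_0$. Interpolate between it and $\xi$ by a cutoff function, supported in $G$ and equal to $1$ on the balls of radius $2\delta$. Doing this for all $G$ gives a perturbation $\xi_{T,j}$.

Choose $\delta'\le\delta$ so that, for all $j$, the $\delta'$-neighbourhood of $Y_0\cap\phi^{-1}(\operatorname{supp}\psi_j)$ lies in $\phi^{-1}(\Delta_j)$. Then $\xi_T=\sum_j(\psi_j\circ\phi)\,\xi_{T,j}$ has the required properties.

\textbf{Step 5.} \emph{The family.}

Choose smooth functions $\chi_1,\dots,\chi_M\ge0$ on $Y$, with supports of diameter less than $\delta'/2$, such that every ball of radius $\delta'/10$ lies in one of the sets $\{\chi_i=1\}$. Put
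$$f(T)=\Big(\int_T\chi_i\,\omega_Y\Big)_i\in\R^M .$$
By monotonicity there is $\kappa>0$ with the following property. If $T,T'$ are admissible and $|f(T)-f(T')|<\kappa$, then $|T|$ lies within $\delta'/2$ of $|T'|$.

Let $\mathcal B_0\subset\R^M$ be a cube whose interior contains the closure of the set of values $f(T)$. Triangulate it with mesh less than $\kappa/4$. For a vertex $v$, choose an admissible $T_v$ with $|f(T_v)-v|<\kappa/2$, if one exists. Let $\xi_v=\xi_{T_v}$, and let $Y_v$ be the open $\delta'$-neighbourhood of $|T_v|$. If none exists, put $\xi_v=\xi$ and $Y_v=\emptyset$.

Give $\mathcal B=\mathcal B_0\times[0,1]$ the prism triangulation. Assign the perturbation $0$ to each vertex $(v,0)$ and $\xi_v$ to $(v,1)$, and interpolate affinely. Let $\cY\subset\mathcal B\times Y$ be the set whose fibre over $(p,\tau)$ is the intersection of the $Y_v$, over all $v$ whose closed star contains $p$. This set is open. By Steps 1 and 4 the interpolated structures are integrable on it. They are linear in the barycentric coordinates, so they extend holomorphically over the complexified simplices. Thus $\cY\to\mathcal B$ is a family of complex 3-folds.

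Let $\cZ_\beta$ be its space of cycles of class $\beta$. All of them are admissible. Define
$$h:\cZ_\beta\to\R^M,\qquad h(p,\tau,T)=p-f(T).$$
Suppose $T$ is admissible and $|f(T)-p|<\kappa/4$. Then $T_v$ exists for every $v$ whose closed star contains $p$, and $|T|$ lies within $\delta'/2$ of $|T_v|$. Hence the cycles in $h^{-1}(0)$ are supported in a compact subset of $\cY$. Their areas are bounded, so $h^{-1}(0)$ is compact. It does not meet the fibres over $\partial\mathcal B_0\times[0,1]$.

Pull back the Thom class of $0\in\R^M$ by $h$. Multiply it by the primary insertions, which are defined through the map $\cY\to Y$. Pairing with the fundamental class of $\mathcal B_0\times\{\tau\}$ gives classes $\alpha_0$ and $\alpha_1$ over the two ends. They have the same image in $H^*_c(\cZ/\mathcal B)$, and so the same invariants.

At $\tau=0$ the family is open in $\mathcal B_0\times Y$, and $h^{-1}(0)$ is the graph of $f$ over the whole cycle space of $Y$ in class $\beta$. So $\alpha_0$ pushes forward to the class defining the primary invariants of $Y$. At $\tau=1$ all perturbations are within $\varepsilon'$ of $\xi$. By Step 2, every component of every cycle of class $\beta$ then has $c_1\ge0$. Pardon's theorem applies to $\alpha_1$, and the proposition follows.
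\end{proof}

\section{Proof of the correspondence}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
The map $\Phi$ is an isomorphism by Lemma \ref{iso}. For the correspondence we use induction on the number of orbifold points.

If there are none, Corollary \ref{nostat} reduces the claim to primary insertions on a smooth projective 3-fold. This case is Proposition \ref{smooth}.

Otherwise choose an orbifold point $x$ and apply Theorem \ref{thm3} to $A_x$. It writes the two sides as the same finite linear combination of corresponding series of $\cY$, with coefficients rational in a root of $q$. The orbifold $\cY$ is terminal and has one orbifold point fewer. The only new insertions are the $\varpi_n$, which Theorem \ref{thm2} allows. So the induction hypothesis applies to every term.

Theorem \ref{thm1} is the case where $A_x=[\lambda_x]$ and no $\varpi_n$ occur.
\end{proof}

\end{document}
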